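\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Afp}{\mathbb{A}_f^p}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Fd}{\check{\mathcal{F}}}
\newcommand{\nn}{\mathsf{n}}

\title[Strong compatibility on Shimura varieties]{Strong compatibility of canonical local systems on Shimura varieties}
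\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(G,X)$ be a Shimura datum. Patrikis showed that the canonical local systems on its Shimura varieties have compatible Frobenius classes away from an unspecified finite set of primes. We prove that at every prime $p$, and at every point over a $p$-adic field, the associated $G$-valued Weil--Deligne representations are Frobenius semisimple, pure, and conjugate under $G$. This includes the case $\ell=p$ and allows any action of inertia. The main step is a Rapoport--Zink uniformization of isogeny classes that uses no integral model with good reduction.
\end{abstract}
\maketitle

\section{Introduction}

Let $(G,X)$ be a Shimura datum with reflex field $E$, and let $\Sh=\lim_K\Sh_K$ be its tower of canonical models. We assume throughout that $Z_G(\QQ)$ is discrete in $Z_G(\Af)$, so that $\Sh\to\Sh_{K_0}$ is a $K_0$-torsor for neat $K_0$. Let $F$ be a finite extension of $\QQ_p$ containing $E$. A point $x\in\Sh_{K_0}(F)$, with a lift $\tilde x$ to the tower, determines
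\[
\rho=(\rho_\ell)_\ell\colon\Gal_F\to K_0\subset G(\Af),\qquad w\tilde x=\tilde x\rho(w).
\]
The component $\rho_p$ is de Rham \cite{LZ}. So for every $\ell$ we have a $G$-valued Weil--Deligne representation $(r_\ell,N_\ell)$ of the Weil group $W_F$. Its coefficient field is $\QQ_\ell$ for $\ell\neq p$ and $\breve\QQ_p$ for $\ell=p$. Choosing an embedding of this field into $\CC$, we regard it as $G(\CC)$-valued. If $x$ corresponds to a motive with $G$-structure, one expects the following.
\begin{enumerate}
\item Each $r_\ell(w)$ is semisimple.
\item The $G(\CC)$-conjugacy class of $(r_\ell,N_\ell)$ is independent of $\ell$ and of the embedding. In particular it is defined over $\QQ$.
\item In each irreducible representation of $G_\CC$, the pair $(r_\ell,N_\ell)$ is pure, in the sense of the weight-monodromy conjecture, of the weight prescribed by $X$.
\end{enumerate}

In abelian type, Kisin \cite{Kis17} proved independence of $\ell$ at primes of hyperspecial level. Kisin and Zhou \cite{KZ1,KZ2} proved (2), including $\ell=p$, for the Mumford--Tate group of an abelian variety with semistable reduction. They point out the difficulty in removing semistability: homomorphisms to $G$ can be conjugate in every linear representation without being conjugate in $G$.

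For general Shimura data, Klevdal--Patrikis \cite{KP} and Huryn--Kedlaya--Klevdal--Patrikis \cite{HKKP} treated the adjoint local systems. Patrikis \cite[Theorem 1.1]{Pat} then treated $G$ itself, using the integral models of Bakker--Shankar--Tsimerman \cite{BST}. His theorem gives an integer $N$ such that, for $p\nmid N$ and $x$ integral, the image of Frobenius in the quotient $G/\!\!/G$ is rational and independent of $\ell$, including $\ell=p$. In that range (1) is proved in \cite{BST} for $\ell\neq p$, and for $\ell=p$ at $\mu$-ordinary points.

We prove all three statements without restriction.

\begin{thm}\label{main}
Let $(G,X)$ be a Shimura datum with $Z_G(\QQ)$ discrete in $Z_G(\Af)$, and let $K_0$ be neat. Let $p$ be any prime, $F/\QQ_p$ a finite extension containing $E$, and $x\in\Sh_{K_0}(F)$. Then {\rm(1)}, {\rm(2)} and {\rm(3)} hold for all primes $\ell$, including $\ell=p$.
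\end{thm}

Applied to lifts of closed points of an integral model, this recovers the equality of Frobenius classes in \cite{Pat} and shows that the crystalline Frobenius is always semisimple. Over number fields it says the following.

\begin{cor}
The Galois representations attached to a point of $\Sh_{K_0}$ over a number field form a strongly compatible $G$-valued system: {\rm(1)--(3)} hold at every finite place $v$. If one $\rho_\ell$ with $v\nmid\ell$ is unramified at $v$, then all of them are, and $\rho_p$ is crystalline at $v$ for $v\mid p$.
\end{cor}

The proof does not use companions or superrigidity. It rests on the next theorem. Here $\mc M$ is the infinite-level local Shimura variety attached to $\rho_p$, and $m_0\in\mc M$ is its tautological point; see \S\ref{recollection}.

\begin{thm}\label{unif}
Suppose that $G_{\QQ_p}$ is quasi-split. There is a unique uniformization $f\colon\mc M\to\Sh$ with $f(m_0)=\tilde x$. It satisfies $wf(m)=f(wm)\rho^p(w)$ for $w\in\Gal_F$, where $\rho^p=(\rho_\ell)_{\ell\neq p}$.
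\end{thm}

Such maps go back to Rapoport--Zink \cite{RZ}. In abelian type they are constructed from isogenies of abelian varieties \cite{Kis17}. In general they are predicted by Scholze's fiber product conjecture, on which see \cite{DHKZ}.

The paper is arranged as follows. In \S\ref{recollection} we collect facts on period maps. In \S\ref{basic} we uniformize the basic locus. There properness gives a covering of the period domain, and rational curves in the period domain show that it is trivial. In \S\ref{uniformization} we prove Theorem \ref{unif}. The Taylor series of $f$ is given by a differential equation, and a maximum principle transfers its convergence from basic points to all points, as in Dwork's transfer theorem. In \S\ref{good} we treat points of potentially good reduction. We show that the Weil group maps into the stabilizer of $f$, and that special points place its image in a connected group of maximal rank. For such groups, elementwise conjugacy implies conjugacy. In \S\ref{ramification} we reduce the remaining points to Shimura varieties in the boundary.

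Several ideas are borrowed. The approximate Hodge--Tate sections of \S\ref{uniformization} follow Scholze \cite{Sch15} and Pilloni--Stroh \cite{PS}. The recurrence arguments of \S\ref{good} adapt Tate's finiteness argument, as used in \cite{Kis17,BST}. Base change to a totally real field is used for a similar purpose in \cite{KZ1,KZ2}.

Our results concern the generic fiber. At bad primes we construct neither canonical integral models nor $F$-isocrystals on their special fibers. Our special points appear only after a base change, so we also do not produce Kottwitz triples for $G$ itself.

\section{Recollection on period maps}\label{recollection}

Put $d=\dim X$ and $C=\CC_p$. Fix an isomorphism $C\cong\CC$ over $E$, and let $E_v\subset\breve E\subset C$ be the completion of $E$ and its completed maximal unramified extension. Analytic spaces are over $C$ unless a field of definition is mentioned, and towers are regarded as diamonds. A point is \emph{classical} if it lies over a point defined over a finite extension of $\breve E$.

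\subsection{The global period maps}
Let $K=K_pK^p$ be neat. Let $S^\tor$ be a smooth projective toroidal compactification of $S=\Sh_K$ with strict normal crossings boundary. Write $S_\infty\subset S^\tor_\infty$ for the $K_p$-tower and its normalization over $S^\tor$. We use the following consequences of \cite{DLLZ}; see \cite[\S\S2, 4]{RC} and \cite[\S4.4]{BP}.

First, the canonical $p$-adic local system is de Rham. The associated filtered $G$-bundle $\mc V$ with logarithmic connection is the canonical extension of the standard principal bundle, so its Kodaira--Spencer map is an isomorphism. Let $\Fd$ be the flag variety of Hodge filtrations, with a base point $o$. Let $\mc P\to S^\tor$ be the bundle of frames of $\mc V$ in which the filtration is $o$. A frame at $y\in S$ identifies, by parallel transport, the formal neighborhoods of $y$ and $o$. We call this the \emph{period map}. Equivalently, $\mf g=\mr{Lie}\,G$ acts on $\mc P$ by logarithmic vector fields.

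The line bundle $\omega=\Omega^d(\log)$ corresponds to the canonical bundle of $\Fd$, which we also call $\omega$. It is semiample and defines the minimal compactification $S^{\min}$. A section of $\omega^k$ is a function on $\mc P$. Its Taylor coefficients in period coordinates are obtained by applying elements of $\mf g$, so they too are regular on $\mc P$, including over the boundary.

Second, there is a Hodge--Tate period map $\xi\colon S^\tor_\infty\to\mc F$ to the opposite flag variety, which is Hecke equivariant on $S_\infty$. A point $\xi\in\mc F$ defines a minuscule modification $\mc E_\xi$ of the trivial $G$-bundle on the Fargues--Fontaine curve. On $S^\tor_\infty$, the fiber of $\mc E_\xi$ at $\infty$ is the pullback of $\mc V$. Filtrations on this fiber parametrize modifications of the inverse type, and the Hodge filtration gives back the trivial bundle. Also $\omega=\xi^*\mc L$, where $\mc L$ is the anticanonical bundle of $\mc F$.

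\subsection{Local Shimura varieties}
We refer to \cite{FF,SW}. Given $\tilde x$ over $F$, let $D=D_{\mr{pst}}(\rho_p)$, with scalars extended to $\breve\QQ_p$. The associated Galois-equivariant bundle is $\mc E_{\xi(\tilde x)}$. Let $\mc D\subset\Fd$ be the open set of filtrations for which its modification is trivial, and let $\mc M\to\mc D$ be the right $G(\QQ_p)$-torsor of trivializations. The spaces $\mc M_{K_p}=\mc M/K_p$ are \'etale coverings of $\mc D$. All are defined over $F$, and $\tilde x$ gives a point $m_0\in\mc M$.

The classical points of $\mc D$ are the weakly admissible filtrations on $D$. The tautological local system is de Rham, with constant connection and tautological filtration. Over $C$ these spaces are the usual period domain and local Shimura variety of the isocrystal $(D,\varphi)$. In particular $\mc D$ is connected \cite{GL}.

Let $J$ be the automorphism group of $(D,\varphi)$, a reductive group over $\QQ_p$. Suppose that $N_p=0$. Then $J(\QQ_p)$ acts on $\mc M$ on the left, commuting with the Weil descent datum, which we write as $w\mapsto w^\circ$ for $w\in W_{E_v}$. By the definition of $r_p$, an element $w\in W_F$ acts on $\mc M$ as $r_p(w)w^\circ$.

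A \emph{uniformization} is a $G(\QQ_p)$-equivariant map $f\colon\mc M\to\Sh$, given by morphisms $f_K\colon\mc M_{K_p}\to\Sh_K$, such that for each $K^p$ some open subgroup of inertia commutes with all the $f_{K_pK^p}$.

\begin{lem}\label{unique}
A uniformization is \'etale at each level. Two uniformizations that agree at one classical point $m$ are equal.
\end{lem}
\begin{proof}
A uniformization identifies the two $p$-adic local systems over a finite extension of $\breve E$. It therefore identifies their filtered connections, and is locally inverse to the period map. At each point $mg$, $g\in G(\QQ_p)$, the two maps induce the same identification of Galois representations, so they have the same formal expansion. Since $\mc D$ is connected, every component of $\mc M_{K_p}$ contains such a point.
\end{proof}

\begin{lem}\label{dimension}
Let $\Omega/C$ be complete and algebraically closed, and let $\mc E$ be a basic $G$-bundle over $\Omega$. Let $y$ be a rank one point of the flag variety $\mc F_\Omega$ or $\Fd_\Omega$ of its modifications. Write $e(y)$ for the transcendence degree of the residue field of $\mc H(y)$ over that of $\Omega$.
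\begin{enumerate}
\item If $e(y)=d$, then $\mc E_y$ is basic.
\item If $G_{\QQ_p}$ is quasi-split, $\mc E_y$ has trivial Kottwitz invariant, and $e(y)\geq d-1$, then $\mc E_y$ is trivial.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\nu$ be the Newton point of $\mc E_y$, and put $c=\langle2\rho_G,\nu\rangle$, where $2\rho_G$ is the sum of the positive roots. Then $e(y)+c\leq d$. This is the dimension formula of \cite[\S4.2]{CS} and \cite[\S5]{CFS}; we recall why it holds over any $\Omega$. Fix a bundle $\mc E'$ of the type of $\mc E_y$. Since $\mc E$ is basic, the space of modifications between $\mc E$ and $\mc E'$ is pro-\'etale over an open subset of the flag variety of $\mc E'$. So its points have residue transcendence degree at most $d$. Its fiber over $y$ is $\mr{Aut}(\mc E')$, whose identity component is an iterated extension of positive Banach--Colmez spaces of total dimension $c$. Each of these is pro-\'etale over an affine space. Choosing Gauss points successively gives a point of transcendence degree at least $e(y)+c$.

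This proves (1). For (2), suppose that $\mc E_y$ is not basic, and let $M$ be the standard Levi subgroup centralizing $\nu$. The Kottwitz invariant in $M$ is a sum $\sum n_\alpha\alpha^\vee$ over Galois orbits of simple roots outside $M$. The $n_\alpha$ are integers, nonnegative by dominance, and not all zero. Hence $c=\sum n_\alpha\langle2\rho_G-2\rho_M,\alpha^\vee\rangle\geq2$, a contradiction.
\end{proof}

\subsection{Points near the boundary}\label{near}
Let $x_0\in S^\tor(F)$, and let $q_1,\dots,q_k$ be equations for the boundary branches through it; we allow $k=0$. On the punctured formal neighborhood of $x_0$, the tower gives a representation of $\hat\ZZ(1)^k\rtimes\Gal_F$. The first factor acts unipotently, with linearly independent logarithms $\nn_1,\dots,\nn_k$. For $z$ in the profinite completion of $(F^\times)^k$, let $\rho_{x_0,z}$ be the restriction along the section given by the Kummer cocycle of $z$.

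As $y\in S(F)$ approaches $x_0$, its representation agrees with $\rho_{x_0,q(y)}$ modulo smaller and smaller open subgroups, by Krasner's lemma. For fixed $\ell\neq p$ the $\ell$-components are equal near $x_0$, because pro-$\ell$ covers of a punctured polydisc are Kummer (compare \cite{Kis99}). Normalizing monodromy operators by a fixed valuation $v$ of $C$, we have
\begin{equation}\label{kummer}
N_\ell(\rho_{x_0,z})=N_\ell(\rho_{x_0,1})+\sum_i v(z_i)\nn_i.
\end{equation}
This also holds for $\ell=p$ as soon as one of these representations is de Rham, and then all are. Indeed, the twist multiplies the period matrix by $\exp(\sum\log[z_i^\flat]\nn_i/t)$, up to a sign convention.

\begin{lem}\label{compact}
For $\ell\neq p$, the set of $y\in S(F)$ with $N_\ell=0$ is compact.
\end{lem}
\begin{proof}
It is closed in $S(F)$ by the case $k=0$. At a boundary point, \eqref{kummer} vanishes for at most one vector $(v(z_i))$. So the set does not accumulate on the boundary.
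\end{proof}

\section{The basic locus}\label{basic}

In this section and the next, $G_{\QQ_p}$ is quasi-split. Let $\mc F^{\mr{bas}}\subset\mc F$ be the open basic locus. In this section only, $\mc D$, $\mc M$ and $J$ refer to the basic isocrystal, with bundle $\mc E_b$. Thus $\mc M\to\mc F^{\mr{bas}}$ is a $J(\QQ_p)$-torsor. Put
\[
Z=S_\infty\times_{\mc F}\mc M,\qquad \bar Z=Z/G(\QQ_p)\longrightarrow\mc D.
\]

\begin{lem}\label{proper}
No boundary point of $S^\tor_\infty$ is basic. Hence $Z\to\mc M$ is proper.
\end{lem}
\begin{proof}
A boundary point is fixed by $\exp(\nn_1)\in K_p$. This element acts nontrivially on $\mc E_\xi$. It acts trivially on the fiber at $\infty$, which is pulled back from $S^\tor$. But the automorphism group $J(\QQ_p)$ of a basic bundle acts faithfully on that fiber.
\end{proof}

\begin{lem}\label{profinite}
Over any quasi-compact open subset of $\mc D$, the space $\bar Z$ is an inverse limit of finite \'etale covers. Near classical points, its local sections are inverse to the period map.
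\end{lem}
\begin{proof}
Work over $\breve E$. Let $M\subset\mc M_{K_p}$ be a quasi-compact open, and let $\pi\colon Z_M\to M$ be the pullback of $\bar Z$. Cover $M$ by finitely many affinoids with \'etale coordinates. Choose a torsion-free compact open $J_0\subset J(\QQ_p)$ preserving each of them. Then $U=Z_M/J_0$ is a quasi-compact rigid space, \'etale over $S$. By \cite[Theorem 1.4]{Har}, after a finite extension it has an \'etale covering by the generic fiber of a strictly semistable $\mr{Spf}\,R$. We take this covering subordinate to that of $M$. Let $Z'$ be the pullback of the $J_0$-torsor $Z_M\to U$.

\emph{The torsor is unramified.} Write a faithful representation of $G$ as a sum of representations $V$ for which $\mc E_b(V)$ is semistable. The bundles $\mc Hom(\mc E_b(V),\mc E_\xi(V))$ have slope zero. Their sum defines a $\QQ_p$-local system $\mathbb V$ on $U$, attached to the torsor by a faithful representation. Taking fibers at $\infty$ shows that $\mathbb V\otimes\hat{\mc O}$ is the pullback of a vector bundle on $U$. So all Sen operators of $\mathbb V$ vanish at the Shilov points of $R[1/p]$.

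Sen's theorem, extended to imperfect residue fields in \cite[Theorem 3.1]{Ohk}, now shows that inertia at these points has finite image. That image is trivial because $J_0$ is torsion-free. By purity of the branch locus, $Z'$ is the generic fiber of $\mr{Spf}\,R_\infty$, where $R_\infty$ is the completed union of finite \'etale $R$-algebras $R_i=R_\infty^{J_i}$.

\emph{Transport.} The $\mathbb B^+_{\mr{dR}}$-lattice of $\mc E_\xi$ at $\infty$ consists of the horizontal sections of $\mc V\otimes\mc O\mathbb B^+_{\mr{dR}}$. On a residue class of $\mr{Spf}\,R$ the torsor is constant, so the resulting trivialization of $\mc V$ is horizontal. There $\pi$ is the period map. Continuous derivations of $R$ extend to $R_\infty$, and it follows that the differential of $\pi$ is the Kodaira--Spencer isomorphism. In particular its Jacobian is invertible in $R_\infty[1/p]$.

Newton's lemma gives a constant $c$ with the following property, for points valued in any affinoid perfectoid. If $n$ is large, $z\in Z'$ and $m\equiv\pi(z)\bmod p^n$, there is a unique $\tau(z,m)\equiv z\bmod p^{n-c}$ above $m$. By uniqueness, for large $n$ this operation descends to $Z_M$, is independent of the choices, and commutes with $J_0$ and with Hecke translations.

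For large $i$, the formula $j\star z=\tau(jz,\pi(z))$ therefore defines an action of $J_i$ on $Z_M$ over $M$. It is free. Indeed, if $j\star z=z$, then $jz$ lies in the small ball $\tau(z,\cdot)$, which injects into $U$; thus $jz=z$.

\emph{The quotients are finite \'etale.} Approximate $\pi$ closely by a map $g\colon\mr{Spa}\,R_i[1/p]\to M$. Its Jacobian is close to that of $\pi$, so $g$ is \'etale. The map $\beta(z)=\tau(z,g(z))$ is congruent to the identity modulo $p$, and so is an automorphism of $Z'$. It satisfies
\[
\pi\beta=g,\qquad\beta(jz)=j\star\beta(z)\quad(j\in J_i).
\]
Thus the $\star$-quotient of $Z'$ by $J_i$ is \'etale over $M$. It is an \'etale covering of the $\star$-quotient of $Z_M$, which is therefore also \'etale over $M$. The latter quotient is proper by Lemma \ref{proper}, hence finite \'etale. Finally, compatibility with Hecke translations shows that $\star$ descends to the image of $M$ in $\mc D$.
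\end{proof}

\begin{prop}\label{trivial}
There is a profinite set $\mr{Ig}$ with $\bar Z\cong\mc D\times\mr{Ig}$.
\end{prop}
\begin{proof}
Fix $a\in\mc D(C)$. As $\mc D$ is connected, it suffices to extend each point $z_0\in\bar Z$ above $a$ to a section. We use Berkovich spaces.

Choose a Borel subgroup $B$ fixing $a$, an opposite Borel $B^-$ with fixed point $a'\in\Fd$, and a regular dominant cocharacter $\lambda$ of $B\cap B^-$. Let $U'\subset B$ be the unipotent group acting simply transitively on the open cell $Ba'$. For $u\in U'$ and $c\in Ba'\cap B^-a$, the formula
\[
\phi_{u,c}(z)=u\lambda(z)c
\]
defines an algebraic family of maps $\PP^1\to\Fd$, with $\phi_{u,c}(0)=ua'$ and $\phi_{u,c}(\infty)=a$. Let $O$ be the open set of $(u,c)$ for which the whole curve lies in $\mc D$.

Suppose that $ua'\in\mc D$, and let $c(u)$ be the Gauss point of the unit polydisc in $Ba'$ over $\mc H(u)$. We claim that $(u,c(u))\in O$. Work over the completed algebraic closure of $\mc H(u)$. If $y=u\lambda(z)c(u)$ with $z\neq0,\infty$, then $c(u)$ is determined by $y$ and the single coordinate $z$. So $e(y)\geq d-1$, and $y\in\mc D$ by Lemma \ref{dimension}.

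Finite \'etale covers of a relative $\PP^1$ come from the base. By Lemma \ref{profinite}, we can therefore transport $z_0$ along these curves to a point of $\bar Z$ above $ua'$, analytically in $(u,c)\in O$. The map $u\mapsto(u,c(u))$ is continuous \cite[\S5.2]{Ber}, and $\mc H(u)$ is algebraically closed in $\mc H(u,c(u))$. So in each finite \'etale quotient of $\bar Z$ we get a continuous section over $\mc D\cap Ba'$ with trivial residue field extensions. Such a section is analytic. It extends across the complement of $Ba'$, since removing a nowhere dense analytic subset does not disconnect a normal space.
\end{proof}

The splitting is unique, hence $J(\QQ_p)$-equivariant. So it defines a morphism
\begin{equation}\label{theta}
(y,m)\longmapsto\Theta(y,m)\in S_\infty,
\end{equation}
where $y\in S_\infty$ is basic and $m$ is a modification of $\mc E_{\xi(y)}$ together with a trivialization. The point $\Theta(y,m)$ has the same bundle as $y$, with modification $m$. For classical $y$, the map $\Theta(y,\cdot)$ is locally inverse to the period map.

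\section{Uniformization}\label{uniformization}

Choose a basis $e_0,\dots,e_r$ of $H^0(\mc F,\mc L)$ over a finite extension of $E_v$, and give $\mc L$ the metric with $\max_j\|e_j\|=1$. If $K_p$ fixes the $e_j$ modulo $p$, this metric descends to $\omega$ on $S^\tor$. Each point of $\mc F(C)$ has a basis of neighborhoods that are polydiscs of the form $\mc U=\{\|e_0\|=1\}$. To see this, take $e_1,\dots,e_r$ vanishing at a nearby algebraic point and divide them by a large power of $p$.

\begin{lem}\label{maximum}
Suppose that $K_p$ fixes the $e_j$ modulo $p$.
\begin{enumerate}
\item There are $n\geq1$ and $s_j\in H^0(S^\tor,\omega^n)$ with $\|s_j-e_j^n\|<1$ on $S^\tor_\infty$.
\item Suppose that $\mc U$ is a polydisc. Let $\mc U_\infty\to\mc U$ be a pro-finite-\'etale cover, and put $Y=S^\tor_\infty\times_{\mc F}\mc U_\infty$. Every function $a\in\hat{\mc O}(Y)$ attains its supremum above the Gauss point of $\mc U$.
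\end{enumerate}
\end{lem}
\begin{proof}
\'Etale locally on $S^\tor$, the $e_j$ are congruent modulo $p$ to sections of $\omega$. Taking norms, their $n$th powers are approximated locally in the analytic topology, for some $n$. By Raynaud's theory, over a finite extension there is then a normal projective model $\mf S'$ of $S^\tor$, with a model $\mf w$ of $\omega^n$ inducing the metric, such that the $e_j^n$ define generating sections of $\mf w$ on the reduced special fiber.

Thus $\mf w$ is semiample on both fibers. By Witaszek's theorem \cite{Wit}, a line bundle on a projective scheme over a $p$-adic ring of integers with this property is semiample. Let $\mf S'\to\mf S$ be the associated contraction. It has connected fibers, and $\mf S$ is a flat model of $S^{\min}$ on which a power of $\mf w$ is ample. Suitable powers of the $e_j^n$ descend to the special fiber of $\mf S$, and further powers lift by Serre vanishing. This gives (1). Note that the $s_j$ define a finite map $\mf S\to\PP^r$.

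For (2), scale $a$ to have supremum $1$. Modulo $p$, it is defined on a finite cover of $\mc U$. Replacing it by a suitable coefficient of its characteristic polynomial reduces us to $\mc U_\infty=\mc U$. After shrinking $K_p$, it is defined modulo $p$ on the open subset $\{\|s_0\|=1\}$ of $S^\tor$. The first paragraph used only normality of $S^\tor$, so it applies at this level.

We may choose $\mf S'$ so that a power of $a$ reduces to a nonzero function on the part $s_0\neq0$ of its reduced special fiber. This function is constant on the fibers over $\mf S$, which are proper and connected. So it is nonzero above a generic point of the special fiber of $\mf S$. That point has dimension $d$, and so does its image in $\PP^r$. Hence $|a|=1$ at a point where the reductions of the $e_j/e_0$ have transcendence degree $d$. Such a point lies above the Gauss point of $\mc U$.
\end{proof}

Now let $\mc M$ be attached to an arbitrary $\tilde x$. For $s\in H^0(S^\tor,\omega^k)$ and $g\in G(\QQ_p)$, the period map at $\tilde xg$ turns $s$ into a formal section $s_g$ of $\omega^k$ at the point $m_0g$ of $\mc M_{K_p}$.

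\begin{prop}\label{continuation}
There is a unique $s^\natural\in H^0(\mc M_{K_p},\omega^k)$ with expansion $s_g$ at $m_0g$ for every $g$.
\end{prop}
\begin{proof}
Uniqueness holds because every component contains some $m_0g$. It therefore suffices to construct $s^\natural$ on a quasi-compact open $M\subset\mc M_{K_p}$, each component of which contains such a point.

Choose a polydisc $\mc U$ around $\xi(\tilde x)$, an affinoid perfectoid pro-finite-\'etale cover $\mc U_\infty$, and a point $\tau_0\in\mc U_\infty(C)$ above $\xi(\tilde x)$. After shrinking, we can trivialize the filtered fiber of $\mc E_\xi$ at $\infty$ over $\mc U_\infty$. The level $K_p$ local Shimura varieties of the bundles $\mc E_\xi$ then form a space \'etale over $\mc U_\infty\times\Fd$. Its fiber at $\tau_0$ contains $M$. Sections of \'etale maps spread out from inverse limits \cite[\S11]{Sch17}. So after shrinking again, this inclusion extends to a map from $\mc U_\infty\times M$ over $\mc U_\infty\times\Fd$. We may assume that it carries the finitely many points $m_0g\in M$ to the corresponding tautological sections.

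By Lemma \ref{dimension}, the Gauss point of $\mc U$ has an affinoid neighborhood $\mc U'$ in the basic locus. Let $Y'\subset Y$ be its preimage, and put $A=\hat{\mc O}(Y)$ and $A'=\hat{\mc O}(Y')$. By Lemma \ref{maximum}, $A$ is a closed subspace of the Banach space $A'$.

The map \eqref{theta} gives $\Theta\colon Y'\times M\to S$, and $\Theta^*\omega$ is the pullback of $\omega$ from $\Fd$. Thus $\hat s=\Theta^*s$ is an analytic section of $\omega^k$ on $M$ with coefficients in $A'$.

Its Taylor coefficients at $m_0g$ are those of the Hecke translate $g^*s$ in period coordinates. This holds at classical points of $Y'$, and so everywhere by density. These coefficients are regular functions on $\mc P$ at some finite level. Our trivialization gives a map $Y\to\mc P$, so they lie in $A$.

The image of $\hat s$ with coefficients in $A'/A$ therefore vanishes to infinite order at a point of each component of $M$. Hence it is zero, and $\hat s$ has coefficients in $A$. Evaluating at $(\tilde x,\tau_0)\in Y$ gives $s^\natural$.
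\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
By uniqueness, $s\mapsto s^\natural$ is a homomorphism of graded rings, compatible with change of level, Hecke operators and the Galois action. We show that it has no base point. We may shrink $K_p$ and use the sections $s_j$ of Lemma \ref{maximum}(1), for one fixed basis.

Let $m\in M(C)$. The Hodge--Tate map of $\mc M$ gives elements $e_j(m)\in\omega_m$, well defined modulo $p$. Choose $j$ with $\|e_j(m)\|=1$. In the family over $\mc U_\infty$ this element varies continuously, so after shrinking it is constant modulo $p$. Then $\|\hat s_j(\cdot,m)-e_j(m)^n\|<1$ on $Y'$. By Lemma \ref{maximum}(2) the same holds on $Y$, so $s_j^\natural(m)\neq0$.

We obtain compatible morphisms $f_K\colon\mc M_{K_p}\to S^{\min}$ sending $m_0g$ to $\tilde xg$. The preimage of the boundary is a nowhere dense analytic subset. If it is nonempty, choose a small disc meeting it only at the center. The map on this disc lifts to $S^\tor$. The $K_p$-tower pulled back to the punctured disc then has monodromy $\exp(\sum a_i\nn_i)\neq1$, with $a_i>0$. But this tower is the restriction of $\mc M\to\mc M_{K_p}$, which is \'etale over the whole disc. So $f_K$ lands in $S$.

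The Galois compatibility of $s\mapsto s^\natural$ gives the stated formula, so $f$ is a uniformization. It is unique by Lemma \ref{unique}.
\end{proof}

Since $f_K$ is \'etale and defined over $F$ when $\rho(\Gal_F)\subset K$, it follows that $D_{\mr{pst}}$ is locally constant on $S(F)$. This is also a case of Shimizu's theorem \cite{Shi}.

\section{Potentially good reduction}\label{good}

For the application to the boundary we allow a slightly larger group. Let $G^+$ be a connected reductive $\QQ$-group containing $G$ as a normal subgroup; the main case is $G^+=G$. Let $X^+$ be the $G^+(\RR)$-orbit of $X$, and put
\[
\Sh^+=G^+(\QQ)\backslash X^+\times G^+(\Af).
\]
This is a disjoint union of translates of Shimura towers for $G$. By functoriality of canonical models, it has a Galois action commuting with $G^+(\Af)$.

\begin{thm}\label{goodthm}
Let $\tilde x\in\Sh$, and let $\rho\colon\Gal_F\to G^+(\Af)$ be a continuous homomorphism with $w\tilde x=\tilde x\rho(w)$ in $\Sh^+$. Suppose that $N_{\ell_0}=0$ for one prime $\ell_0\neq p$. Then $N_\ell=0$ for all $\ell$. The $r_\ell$ are semisimple, pure, and conjugate under $G^+(\CC)$, for all $\ell$ and all embeddings.
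\end{thm}

The image of $\rho$ in $(G^+/G)(\Af)$ is rational and compact, hence finite. So $\rho$ is $G$-valued on an open subgroup. We write $F'$ for a sufficiently large finite extension of $F$. Define $J^+$ and $\mc M^+=\mc M\times^{G(\QQ_p)}G^+(\QQ_p)$ using $G^+$. Uniformizations extend equivariantly to $\mc M^+\to\Sh^+$. Lemma \ref{unique} applies to each translate of $\mc M$, and shows that the formula in Theorem \ref{unif} holds on all of $\Gal_F$.

\subsection{Base change}
Let $\nu$ be the slope cocharacter of $D$, and let $\{\mu\}$ be the class of cocharacters splitting the Hodge filtration. Call a maximal torus $T\subset J$ \emph{good} if:
\begin{itemize}
\item it has a $\QQ_p$-cocharacter that is regular in $G$; and
\item every $w\in W_{E_v}$ fixes some $\mu_T\in X_*(T)\cap\{\mu\}$ whose average under $\Gal_{\QQ_p}$ is $\nu$.
\end{itemize}
For such a $\mu_T$, the filtration $\Fil(\mu_T)$ on $(D,\varphi)$ is weakly admissible. Indeed, the Harder--Narasimhan filtration is $T$-stable, and $\mu_T$ and $\nu$ agree on rational characters of $T$. A good torus contains \emph{hyperbolic} elements, meaning elements $t\in T(\QQ_p)$ with $|\alpha(t)|\neq1$ for all roots $\alpha$ of $G$.

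Any finite extension $L_p/\QQ_p$ has the form $L\otimes\QQ_p$ with $L$ totally real. Put $G'=G\cdot\Res_{L/\QQ}G_L^{\mr{der}}$ inside $\Res_{L/\QQ}G_L$, and define $G^{+\prime}$ in the same way. Then $X$ extends to a Shimura datum for $G'$, with the same reflex field and the same connected center. Over $\CC$, the inclusion $G^+\subset G^{+\prime}$ has a retraction. So it suffices to prove Theorem \ref{goodthm} after such a base change.

\begin{lem}\label{basechange}
Let $L_p/\QQ_p$ be a sufficiently large Galois extension. Then $G'_{\QQ_p}$ is quasi-split, $L_p$ splits every maximal torus of $J$, and $T'=J'\cap\Res_{L_p/\QQ_p}T$ is good for every split maximal torus $T\subset J_{L_p}$.
\end{lem}
\begin{proof}
There are finitely many conjugacy classes of maximal tori, so only the second condition of goodness needs proof. A cocharacter of $T'$ in $\{\mu\}$ is a function $\sigma\mapsto\mu_\sigma\in X_*(T)$ on $\Gal(L_p/\QQ_p)$. Here $\mu_\sigma$ must lie in a Weyl orbit that depends only on the coset of $\sigma$ modulo $\Gal(L_p/E_v)$. The Galois average is the mean of this function.

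By Mazur's inequality, $\nu$ is the mean over these cosets of rational convex combinations of elements of the corresponding orbits. Let $n$ be a common denominator; it is independent of $L_p$. If $L_p$ contains a $(\ZZ/n)^2$-extension of $E_v(\zeta_n)$, then every cyclic subgroup of $\Gal(L_p/E_v)$ has index divisible by $n$. We can then realize the combinations by a function constant on the orbits of $w$.
\end{proof}

\begin{lem}\label{semisimple}
We have $N_p=0$, and each $r_p(w)$ is semisimple.
\end{lem}
\begin{proof}
We may assume that $\rho$ is $G$-valued and $\rho_p$ is semistable. Let $\phi$ be a Frobenius element. After a base change, $r_p(\phi)$ lies in a Borel subgroup $B_J\subset J$ containing a good torus $T$. Let $B\subset G_{\breve\QQ_p}$ be the product of $B_J$ with the unipotent radical of the slope parabolic, chosen so that its Lie algebra contains $N_p$.

The cell $B\cdot\Fil(\mu_T)$ is defined over some $F'$ and has an $F'$-point. A regular $B$-dominant $\QQ_p$-cocharacter of $T$ filters $D$ by $(\varphi,N)$-submodules. At this point the associated graded object is $(D,\varphi,0,\Fil(\mu_T))$. So the point is weakly admissible, and its Galois representation takes values in a Borel subgroup of $G_{\QQ_p}$.

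Lift the point to $m\in\mc M$ and put $\tilde y=f(m)$. Choose $t$ in that Borel subgroup so that conjugation by $t^{-1}$ contracts its unipotent radical. After enlarging $F'$, all $\tilde yt^n$ with $n\geq0$ lie over points of $S(F')$ with $N_{\ell_0}=0$. By Lemma \ref{compact} they have a limit point, whose $p$-adic representation takes values in a torus. Its Weil--Deligne representation is semisimple and has $N=0$. By local constancy of $D_{\mr{pst}}$, it is isomorphic to $(r_p,N_p)$ over $F'$.
\end{proof}

For large $F'$, the Zariski closure of $r_p(W_{F'})$ is now a torus centralized by $r_p(W_F)$. Centralizers of tori are connected, so each $r_p(w)$ lies in a maximal torus of $J^+$ containing it. After the base change of Lemma \ref{basechange}, we may and do assume:
\begin{equation}\label{assumption}
\text{each $r_p(w)$ centralizes a good torus containing $r_p(W_{F'})$.}
\end{equation}

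\subsection{The stabilizer of a uniformization}
The group $J^+(\QQ_p)\times G^+(\Afp)$ acts on uniformizations on the right, by $(f\cdot(j,g))(m)=f(jm)g$. Let $\Gamma$ be the stabilizer of $f$. We write its elements as $\gamma=(\gamma_p,\gamma^p)$.

\begin{lem}\label{stabilizer}
\leavevmode
\begin{enumerate}
\item The intersection of $\Gamma$ with $J(\QQ_p)\times G(\Afp)$ is discrete.
\item Let $\gamma\in\Gamma$, and suppose that $\gamma_p$ fixes a classical point of $\mc D$. Lift this point to $m$, and write $f(m)=[h,g]$ and $\gamma_pm=m\gamma_p'$. Then $(\gamma_p',\gamma^p)=g^{-1}\delta g$ for some $\delta\in G^+(\QQ)$ fixing $h$. All components of $\gamma$ are geometrically conjugate to $\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
If $(j,g)\in\Gamma$ is small, then $f_K(jm_0)=f_K(m_0)$. Since $f_K$ is locally injective, $jm_0=m_0k$ with $k\in K_p$. Then $kg\in K$ fixes $\tilde x$, so $k=g=1$ and $j=1$.

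In (2), the element $(\gamma_p',\gamma^p)$ fixes $[h,g]$, which gives $\delta$. The $p$-adic comparison isomorphism conjugates $\gamma_p$ to $\gamma_p'$.
\end{proof}

We need a standard fact about hyperbolic elements. Let $t\in T(\QQ_p)$ be hyperbolic. Let $Z_T$ be the centralizer of $T$ in $J^+$, and let $U,U^-\subset J$ be the unipotent groups contracted by $t$ and $t^{-1}$.

\begin{lem}\label{contraction}
Let $j$ vary in a compact subset of the big cell $UZ_TU^-$. For large $n$, the element $jt^n$ is $J(\QQ_p)$-conjugate to $zt^n$, with $z$ in a fixed compact subset of $Z_T(\QQ_p)$.
\end{lem}
\begin{proof}
For large $n$, the element $jt^n$ acts as a contraction on a fixed compact open subset of the cell $U\subset J^+/Z_TU^-$. Conjugating by its fixed point gives $bt^n$ with $b\in Z_TU^-$ bounded. If $z$ is the Levi part of $b$, then $zt^n$ has no eigenvalue $1$ on $\mr{Lie}\,U^-$. So $bt^n$ is $U^-$-conjugate to $zt^n$.
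\end{proof}

\begin{prop}\label{tori}
Let $\theta\in\Gamma$, and suppose that $\theta_p$ centralizes a good torus $T$ containing $r_p(W_{F'})$.
\begin{enumerate}
\item There is $\gamma\in\Gamma$ commuting with $\theta$, such that $\gamma_p$ is hyperbolic in a good torus $T_1$. If $m$ lies above a $T_1$-fixed classical point of $\mc D$, then $f(m)$ is special.
\item There is a connected reductive $\QQ$-subgroup $I\subset G^+$ of maximal rank, and a homomorphism $I(\QQ)\to\Gamma$ whose image contains $\theta$ and $\gamma$. Each component of this homomorphism is conjugate to the inclusion.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $m$ above some $\Fil(\mu_T)$ and a hyperbolic $t\in T(\QQ_p)$. The filtration is defined over $F'$, and $t$ commutes with $\Gal_{F'}$. So the points $f(t^nm)$ are Hecke translates of $f(m)$ with the same Galois representation and the same Hodge--Tate period. By Lemma \ref{compact}, a subsequence converges to a point $\tilde y\in\Sh$, again with this representation. Theorem \ref{unif} gives a uniformization $f_\infty$ of the same space $\mc M$ with $f_\infty(m)=\tilde y$.

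Since $f_\infty$ is \'etale, along the subsequence we can write
\[
f(t^nm)=f_\infty(m_n)k_n,\qquad m_n\to m,\quad k_n\to1\text{ in }G(\Afp).
\]
The points $m_n$ and $m$ have the same Galois representation, so $m_n=j_nm$ with $j_n\in J(\QQ_p)$. Moreover $j_n\to1$, because the fiber of $\mc M\to\mc F$ is a torsor under $\mr{Aut}(\mc E_\xi)$, which projects continuously onto $J(\QQ_p)$. By Lemma \ref{unique},
\[
f=f_\infty\cdot c_n,\qquad c_n=(j_nt^{-n},k_n).
\]
The elements $c_n\theta c_n^{-1}=(j_n\theta_pj_n^{-1},k_n\theta^pk_n^{-1})$ stabilize $f_\infty$ and converge. By Lemma \ref{stabilizer}(1) they are eventually constant. So for large $n$ and $n'$, the element $\gamma=c_n^{-1}c_{n'}\in\Gamma$ commutes with $\theta$. Its $p$-component is conjugate to $j_n^{-1}j_{n'}t^{n-n'}$. Take $n$ much larger than $n'$. By Lemma \ref{contraction}, $\gamma_p$ is then hyperbolic in a conjugate $T_1$ of $T$. In particular its centralizer in $G$ is a maximal torus.

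Now let $m$ lie above any $T_1$-fixed classical point, and write $f(m)=[h,g]$. Lemma \ref{stabilizer}(2) attaches to $\gamma$ an element $\delta\in G(\QQ)$ fixing $h$. So $h$ factors through the rational torus $Z_G(\delta)$. This proves (1).

For (2), put $I=Z_{G^+}(\delta)$. It is the centralizer of that torus, so it is connected reductive of maximal rank. For $\delta'\in I(\QQ)$, the element $k=g^{-1}\delta'g$ fixes $f(m)$. By the reciprocity law at the special point $f(m)$, its component $k_p$ commutes with an open subgroup of inertia. So $mk_p=jm$ for some $j\in J^+(\QQ_p)$, and $(j,k^p)\in\Gamma$ by Lemma \ref{unique}. This defines the homomorphism.

Finally, $\theta_p$ commutes with $\gamma_p$, so it centralizes $T_1$ and fixes the filtration of $m$. By Lemma \ref{stabilizer}(2), $\theta$ comes from a rational element commuting with $\delta$, that is, from $I(\QQ)$.
\end{proof}

\begin{lem}\label{galois}
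An open subgroup of inertia lies in the kernel of $\rho^p$. For every $w\in W_F$, the element $\theta(w)=(r_p(w),\rho^p(w))$ lies in $\Gamma$.
\end{lem}
\begin{proof}
Apply Proposition \ref{tori} with $\theta=1$. Choose $\mu_{T_1}$ fixed by $w$, let $E'/E_v$ be its field of definition, and take $m$ above $\Fil(\mu_{T_1})$. The descent datum fixes this filtration, so $u^\circ m=m\,c(u)$ for $u\in W_{E'}$. The homomorphism $c$ takes values in the torus of $G_{\QQ_p}$ corresponding to $T_1$. Its $p$-adic Weil--Deligne representation is trivial, since $u^\circ$ acts on $D$ by the corresponding power of $\varphi$.

At the special point $f(m)$, the reciprocity law reads $uf(m)=f(m)c'(u)$. Here $c'$ is the local Artin map followed by the reflex norm. It takes values in the same torus and has no component away from $p$. By Lubin--Tate theory, its Weil--Deligne representation is trivial as well (see \cite[Appendix B]{Con}).

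For $u$ in a small open subgroup of inertia, we also have $uf(m)=f(m)c(u)\rho^p(u)$. Neat groups act freely, so $\rho^p(u)=1$ and $c(u)=c'(u)$. In particular the two characters have the same Hodge--Tate cocharacter, so $E'$ is the local reflex field of the special point. The character $c^{-1}c'$ of $W_{E'}$ has finite image on inertia and trivial Weil--Deligne representation. Hence $c=c'$.

Thus the uniformizations $w\circ f\circ(w^\circ)^{-1}$ and $f$ agree at $w^\circ m$, and are equal. Comparing with Theorem \ref{unif}, we get
\[
f(w^\circ m')=wf(m')=f(r_p(w)w^\circ m')\rho^p(w)
\]
for all $m'$. This says that $\theta(w)\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{goodthm}]
All $N_\ell$ vanish, by Lemmas \ref{semisimple} and \ref{galois}. By \eqref{assumption}, Proposition \ref{tori} applies to each $\theta(w)$. So its components are conjugate to one element $\delta_w\in G^+(\QQ)$ fixing a point of $X^+$. This element is semisimple because $r_p(w)$ is.

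For $w\in W_{F'}$ we have $\delta_w\in G(\QQ)$. The stabilizer of a point in $G(\RR)$ is compact modulo the maximal $\QQ$-split central torus. So the complex absolute values of the eigenvalues of $\delta_w$ are determined by the rational characters $\chi$ of $G$. Up to finite order, $\chi\circ\rho_\ell$ is the power of the cyclotomic character prescribed by the weight. This proves purity.

Fix $\ell\neq p$ and embeddings of the coefficient fields at $p$ and $\ell$. Let $H$ be the identity component of the Zariski closure of $\Gamma$ in $G^+_\CC\times G^+_\CC$. Each group $I$ of Proposition \ref{tori} is connected, with Zariski dense rational points. So $H$ contains the images of these groups, and in particular contains $\theta(W_F)$.

We claim that the two projections $H\to G^+/\!\!/G^+$ agree. Let $\gamma$ be as in Proposition \ref{tori}. The $\eta\in\Gamma\cap H$ with $\eta_p$ in the big cell of $\gamma_p$ are Zariski dense in $H$. For such an $\eta$ and large $n$, Lemma \ref{contraction} shows that $\eta_p\gamma_p^n$ centralizes a good torus, and so fixes a classical point of $\mc D$. By Lemma \ref{stabilizer}(2), the projections agree at $\eta\gamma^n$. The Zariski closure of these elements contains $\eta$, which proves the claim.

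The Zariski closure of $\theta(W_F)$ is a finite extension of a torus. By Mostow's theorem it lies in a Levi subgroup $H_1$ of $H$. By the claim, the kernel of either projection $H_1\to G^+$ is unipotent, hence trivial. The groups $I$ show that $H_1$ has the same rank as $G^+$.

Applying the claim to a Zariski dense element of a maximal torus of $H_1$, we can conjugate one projection so that the two agree on this torus. They then send each root subgroup of $H_1$ onto the same root subgroup of $G^+$. So they differ by an automorphism of $H_1$ that is trivial on a maximal torus, and such an automorphism is inner. Restricting to $\theta(W_F)$ shows that $r_p$ and $r_\ell$ are conjugate. The prime $\ell$ and both embeddings were arbitrary.
\end{proof}

\section{Ramification}\label{ramification}

Let $x$ be as in Theorem \ref{main}. By Theorem \ref{goodthm}, we may assume that $N_\ell\neq0$ for all $\ell\neq p$. Fix an auxiliary prime $\ell_0\neq p$. It suffices to prove the theorem for the primes $\ell\neq\ell_0$, since $\ell_0$ is arbitrary.

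The image of $\rho_{\ell_0}$ normalizes the line spanned by $N_{\ell_0}$. It therefore lies in the parabolic subgroup defined by a Jacobson--Morozov cocharacter $\lambda$ of $N_{\ell_0}$. Put $\tilde x_n=\tilde x\lambda(\ell_0)^{-n}$. The representations of these points are constant away from $\ell_0$. They converge to a representation $\rho'$ with $N_{\ell_0}=0$, and all take values in one compact open subgroup $K_1$.

Choose a neat normal subgroup $K=\prod_\ell K_\ell$ of $K_1$. The images $x_n$ of the $\tilde x_n$ lie in $S(F')$ for a single finite extension $F'$. Choose $S^\tor$ to be $K_1$-equivariant, and let $\Lambda\subset S^\tor(F')$ be the compact set of limit points of the $x_n$. It lies in the boundary, because $\rho_{\ell_0}$ is locally constant in the interior.

We use the following part of Pink's description of the boundary and its canonical model \cite[Chapters 4, 6, 7 and Theorem 12.4]{Pink}. Let $\tilde x_0$ be a boundary point of the full toroidal tower over $S^\tor$. It determines a rational parabolic $Q\subset G$ with Levi quotient $G_1^+$, a normal subgroup $G_1\subset G_1^+$, a Shimura datum $(G_1,X_1)$ satisfying our hypothesis on the center, and a point $\tilde y\in\Sh(G_1,X_1)$. After conjugating by a fixed element of $G(\Af)$, the following hold.
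\begin{enumerate}
\item[(a)] If $w\tilde x_0=\tilde x_0k$ with $k\in K_1$, then $k\in Q(\Af)$. Its image $\bar k\in G_1^+(\Af)$ satisfies $w\tilde y=\tilde y\bar k$ in the space $\Sh^+$ of $G_1\subset G_1^+$.
\item[(b)] The weight of $X_1$, lifted to $Q$, grades $\mf g$ in degrees $-2,\dots,2$, and $\mr{Lie}\,Q$ is the nonpositive part. Along the stratum, the degree $-2$ part $\mf u$ gives a local system that becomes a sum of copies of $\QQ_\ell(1)$ after a finite extension.
\item[(c)] Up to a common scalar, the $\nn_i$ are rational points in the closure of an open homogeneous self-adjoint cone in $\mf u_\RR$. Their sum lies in the open cone.
\end{enumerate}
Call an element of $\mf u_\CC$ \emph{nondegenerate} if it lies in the open orbit of $G_1^+$. Elements whose real part lies in the open cone are nondegenerate. In each irreducible representation of $G$, the monodromy filtration of a nondegenerate element is, up to shift, the weight filtration of $X_1$; see \cite[Chapters II, III]{AMRT}.

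\begin{lem}\label{weilpart}
For $\ell\neq\ell_0$, the $r_\ell$ are semisimple and conjugate under $G(\CC)$. For the parabolic $Q$ attached to any limit point of the $\tilde x_n$, we have $N_\ell\in\mf u$, and $r_\ell$ is pure of the indicated weight on each graded piece of the weight filtration.
\end{lem}
\begin{proof}
Let $\tilde x_0$ be such a limit point. Then $w\tilde x_0=\tilde x_0\rho'(w)$ for all $w\in\Gal_F$. By (a), $\rho'$ takes values in $Q(\Af)$, and Theorem \ref{goodthm} applies to its Levi quotient. So the Levi quotients of the $r_\ell$ are semisimple, pure and conjugate.

By (b), Frobenius has weights $-1$ and $-2$ on the Lie algebra of the unipotent radical of $Q$. It is therefore semisimple. Its weight decomposition singles out a Levi subgroup of $Q$. This subgroup contains $r_\ell(W_F)$, because a power of Frobenius is central in that image. Hence $r_\ell$ is conjugate to its Levi quotient. Finally, $N_\ell$ has weight $-2$.
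\end{proof}

For $\ell=p$, the operator $N_p$ is a $\varphi$-eigenvector in $D_{\mr{st}}(\mf u)$ with the eigenvalue of $\QQ_p(1)$. By (b) we can regard it as an element of $\mf u\otimes\QQ_p$, as for the other primes.

\begin{lem}\label{nondegenerate}
For $\ell\neq\ell_0$, the element $N_\ell$ is nondegenerate.
\end{lem}
\begin{proof}
We use the notation of \S\ref{near}, over $F'$. Let $x_0\in\Lambda$. Along a subsequence, $x_n\to x_0$ and $q(x_n)$ converges to some $z$ in the profinite completion of $(F'^\times)^k$. Then $\rho_\ell$ is $K_\ell$-conjugate to the $\ell$-component of $\rho_{x_0,z}$. In particular \eqref{kummer} applies at $x_0$, even for $\ell=p$.

For $y\in S(F')$ near $x_0$, let $N(y,x_0)$ be the $K_\ell$-conjugacy class of
\begin{equation}\label{linear}
N_\ell(\rho_{x_0,1})+\sum_iv(q_i(y))\nn_i\in\mf u\otimes\QQ_\ell.
\end{equation}
Along our subsequence, $N(x_n,x_0)$ converges to the class of $N_\ell$. All $v(q_i(x_n))$ tend to $+\infty$. So by (c), after embedding $\QQ_\ell$ into $\CC$, the real part of \eqref{linear} eventually lies in the open cone. Thus $N(x_n,x_0)$ is nondegenerate for large $n$. It remains to show that these compact classes are eventually constant.

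First, the points $x_0'\in\Lambda$ near $x_0$ lie on the same stratum as $x_0$. Indeed, near $x_0$ the operator $N_{\ell_0}$ is given exactly by \eqref{kummer}, and it tends to zero along the $x_n$. The $\nn_i$ are independent. So if $q_i(x_0')\neq0$, then $v(q_i(x_0'))$ must equal one fixed $\ell_0$-adic number. This is impossible for $x_0'$ close to $x_0$.

Next, the representations $\rho_{x_0',1}$ form a local system on that stratum, and its monodromy operator at $\ell$ is locally constant on $F'$-points. For $\ell\neq p$ this follows from local constancy of the representation. For $\ell=p$, the local system is de Rham at $x_0$, hence near $x_0$ by \cite{LZ}. By Shimizu's theorem \cite{Shi}, it is then horizontal semistable \'etale locally around $x_0$, so its $(\varphi,N)$-module is constant there.

By compactness of $\Lambda$, we can therefore define a single class $N(y)$ for $y$ near $\Lambda$, which agrees with $N(y,x_0)$ sufficiently close to each $x_0\in\Lambda$.

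Finally, suppose that $N(x_n)\neq N(x_{n+1})$ for infinitely many $n$. The pair $(x_n,x_{n+1})$ comes from a point $x_n'$ of a fixed Hecke correspondence at $\ell_0$, defined over a fixed finite extension. Compactify the correspondence so that both projections extend to $S^\tor$, and pass to a subsequence with $x_n'\to x_0'$. Both projections preserve the $\ell$-adic local system. They pull back boundary equations to monomials times units, and units have locally constant valuation. So for large $n$, both $N(x_n)$ and $N(x_{n+1})$ equal the class \eqref{linear} computed at $(x_n',x_0')$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{weilpart} gives (1). Together with Lemma \ref{nondegenerate}, it gives (3).

For (2), conjugate so that all the $r_\ell$ equal one homomorphism $r$. Each $N_\ell$ lies in the subspace $\mf g(r)\subset\mf g_\CC$ on which $W_F$ acts by the norm character. By purity, $\mr{ad}(N_\ell)$ maps the weight $0$ part of $\mf g_\CC$ onto the weight $-2$ part. Taking isotypic components gives $[\mf g^r,N_\ell]=\mf g(r)$. So each $N_\ell$ lies in an open orbit of the centralizer of $r$ on $\mf g(r)$. There is only one open orbit, and hence the pairs $(r_\ell,N_\ell)$ are conjugate.
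\end{proof}

\end{document}
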